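\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rd}{\mathrm{d}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{mainth}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
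\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Equidistribution with a subexponential error]{Equidistribution of
preperiodic parameters in arbitrary holomorphic families, with a
subexponential error}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $c$ be a marked critical point of a holomorphic family $f$ of rational
functions. We show that the normalized divisors $f^n(c)=f^k(c)$ converge to
the activity current exponentially fast and uniformly in $k<n$, whatever the
parameter space is. This removes the global assumption from a theorem of
Dujardin--Favre, as Okuyama had done for $k=0$ without a rate. The underlying
estimate holds for non-critical marked points too. Once the contribution of the
persistently superattracting cycles is subtracted, the error before
normalization is $O(\eta^n)$ for every $\eta>1$. We also obtain a rate in the
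Bassanelli--Berteloot approximation of the bifurcation current.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By Montel's theorem, a parameter at which a marked critical point is active is
accumulated by parameters at which this point is preperiodic. Dujardin--Favre
\cite[Theorems 1 and 4.2]{DF08} strengthened this to an equidistribution
theorem. Their proof uses the maximum principle, and so needs a global
assumption on the parameter space, such as quasi-projectivity. Okuyama
\cite{Okuyama14} showed that no assumption is needed for the parameters at
which the critical point is \emph{periodic}. We show that none is needed for
any sequence of preperiods, that the marked point need not be critical, and that
the convergence is exponentially fast, with an exponent which cannot be improved
in general. For background, see the surveys \cite{Berteloot13,Dujardin14}.

\subsection{Equidistribution towards the activity current}

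Throughout, $f:\Lambda\times\bP^1\to\bP^1$ is a holomorphic family of rational
functions $f_\lambda=f(\lambda,\cdot)$ of degree $d>1$ over a connected complex
manifold $\Lambda$ of dimension $N$. A \emph{marked point} is a holomorphic map
$a:\Lambda\to\bP^1$. We write
\[
F_n(\lambda):=f_\lambda^n(a(\lambda))\qquad(n\ge0),
\]
and call $a$ \emph{persistently preperiodic} if $F_n\equiv F_k$ for some $n>k$.

\begin{definition}
For $n>k\ge 0$, let $\Per_a(n,k):=[F_n=F_k]$ be the current of integration,
with multiplicities, over the divisor $F_n=F_k$; it is $0$ by convention if
$F_n\equiv F_k$. The \emph{activity current} of $a$ is
$T_a:=\lim_{n\to\infty}F_n^*\omega/d^n$, where $\omega$ is the Fubini--Study
form of mass $1$.
\end{definition}

Given currents $R_{n,k}$ and numbers $M_{n,k}>0$, we write
$R_{n,k}=O(M_{n,k})$ if for every compact $Q\subset\Lambda$ there is $C>0$ such
that
\[
|\langle R_{n,k},\varphi\rangle|\le C\,M_{n,k}\,\|\varphi\|_{C^2}
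\]
for all $n>k\ge0$ and all $(N-1,N-1)$-forms $\varphi$ of class $C^2$ supported
in $Q$.

\begin{definition}[persistently superattracting cycles]\label{def:S}
Let $S$ be the set of $(\lambda_0,z_0)\in\Lambda\times\bP^1$ such that $z_0$ is
a superattracting periodic point of $f_{\lambda_0}$ whose holomorphic
continuation $z(\lambda)$ is superattracting for all $\lambda$ near
$\lambda_0$. It is a finite unramified covering of $\Lambda$, possibly empty
(Lemma \ref{lem:covering}). Each component of $S$ has an exact period $q$ and a
generic value $s$ of the local degree of $f_\lambda^q$ at $z(\lambda)$.

A union $Z$ of components of $S$ is \emph{admissible} if it is invariant under
$(\lambda,z)\mapsto(\lambda,f_\lambda(z))$. We let $\delta(Z)$ be the maximum of
$s^{1/q}$ over the components of $S\setminus Z$, with $\delta(S):=1$. For
$p\in\bN$, let $Z_p$ be the union of the components of $Z$ with $q|p$, and let
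$\deg Z_p$ be its number of sheets. Finally, set
\[
\Per_a^Z(n,k):=\Per_a(n,k)-\sum_{z\in Z_{n-k}}[F_k=z],
\]
where $z$ runs over the local sections of $Z_{n-k}$.
\end{definition}

Thus $\Per_a^\emptyset(n,k)=\Per_a(n,k)$, and in general $\Per_a^Z(n,k)$ is
$\Per_a(n,k)$ without the components on which the orbit of $a$ lands in $Z$.
Our main result is the following.

\begin{mainth}\label{th:main}
Let $a$ be a marked point of $f$ which is not persistently preperiodic, and let
$Z$ be admissible. Then for every $\eta>1$,
\begin{equation}\label{eq:main}
\Per_a^Z(n,k)=\bigl(d^n+(1-\deg Z_{n-k})d^k\bigr)T_a
+O\bigl(\eta^n\delta(Z)^k\bigr).
\end{equation}
In particular, the error is $O(\eta^n)$ if $Z=S$ or if $k=0$.
\end{mainth}

Let $E$ be the union of the components of $S$ with $s=d^q$. It is admissible,
and its number of sheets $e\in\{0,1,2\}$ is the number of exceptional points of
a generic $f_\lambda$. Put $\delta_f:=\delta(E)$, so that
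\[
1\le\delta_f<d.
\]
For a marked critical point $c$, let $\Per_c^*(n)$ be the part of the divisor
$\Per_c(n,0)$ on which $c$ has exact period $n$. Put
$d_n:=\sum_{m|n}\mu(n/m)(d^m+1)\sim d^n$, where $\mu$ is the M\"obius function.

\begin{mainth}\label{th:critical}
For every marked critical point $c$ of $f$ and every $\eta>1$,
\begin{gather}
\frac{\Per_c(n,k)}{d^n+d^{(1-e)k}}
=T_c+O\Bigl(\frac{\eta^n\delta_f^k}{d^n}\Bigr),\label{eq:DF}\\
\frac{\Per_c^*(n)}{d_n}=T_c+O\Bigl(\frac{\eta^n}{d^n}\Bigr).\label{eq:exact}
\end{gather}
In particular, the left hand side of \eqref{eq:DF} tends to $T_c$ exponentially
fast along every sequence $0\le k(n)<n$.
\end{mainth}

The convergence in \eqref{eq:DF} is the conclusion of
\cite[Theorem 4.2]{DF08}, now with no assumption on $\Lambda$. Its case $k=0$
and the convergence in \eqref{eq:exact} form the main theorem of
\cite{Okuyama14}. For the family $z^d+\lambda$, the case $k=0$ goes back to Levin
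\cite{Levin90}.

Rates were known for particular families. For $z^d+\lambda$, Favre and
Rivera-Letelier \cite{FRL06} found one by arithmetic methods, and
Gauthier--Vigny \cite{GV17} obtained $O(n/d^n)$ for $k=0$; see also
\cite{Okuyama18}. For centers of hyperbolic components in moduli spaces, see
\cite{GV17,GOV19}. For a constant family with $a=\mathrm{Id}$ on $\Lambda=\bP^1$
and $k=0$, Okuyama \cite{Okuyama26} has recently obtained $O(n/d^n)$. For
non-critical marked points in non-constant families, the closest results known
to us concern algebraic families over number fields \cite{CR21,Gauthier21}.

\begin{remark}[sharpness]
The factor $\delta_f^k$ in \eqref{eq:DF} is needed. Take $d\ge3$,
$f_\lambda(z)=\lambda z^{d-1}(z-1)$ on $\Lambda=\bC^*$, and $c=(d-1)/d$, so that
$\delta_f=d-1$. At the parameter where $F_1=1$, the function $F_n-F_k$ vanishes
to order $(d-1)^{k-2}$ for $k\ge2$, while $T_c=0$ nearby.

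The factor $\eta^n$ cannot be replaced by $o(n)$. For $z^2+\lambda$ and $c=0$ we
have $\delta_f=1$, and $F_{k+1}-F_k=(F_k-F_{k-1})(F_k+F_{k-1})$ vanishes to order
$k+1$ at $\lambda=0\notin\supp T_c$. We do not know whether $\eta^n$ can always
be replaced by $n$, as it can in the two cases of \cite{GV17,Okuyama26} just
mentioned.
\end{remark}

The proof in \cite{Okuyama14} rests on Przytycki's lower bound for the distance
between $f^n(c)$ and $c$. No such pointwise bound is available for $k>0$ or for
non-critical points, and we argue by rescaling instead. Suppose that $F_n$ and
$F_k$ are extremely close on a tiny ball. We enlarge the ball until some $F_j$
has a large derivative, and rescale near its boundary. This produces a backward
orbit of entire maps under a single rational function $g$. The choice of the
scale forces $g$ to expand along this orbit. The closeness of $F_n$ and $F_k$
forbids this, unless a superattracting cycle intervenes.

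The reduction to potentials is that of \cite{DF08,Okuyama14}. We also use the
reparametrization method of Zalcman and Brody \cite{Zalcman75,Brody78}. The
comparison of parameter space with the dynamical plane by rescaling goes back
to Tan Lei \cite{Tan90}; see also Ji--Xie \cite{JX23}.

\subsection{Equidistribution towards the bifurcation current}

The \emph{bifurcation current} $T_f$ is the $\rd\rd^c$ of the Lyapunov exponent
of $f_\lambda$ for its measure of maximal entropy \cite{DeMarco03}. Let
$\Per_f^*(n,0)$ be the divisor of the $n$-th multiplier polynomial
$p_n^*(\cdot,0)$, as in \cite[\S1.2]{Okuyama14}. This function vanishes exactly
where $f_\lambda$ has a superattracting cycle of exact period $n$.

\begin{mainth}\label{th:bif}
For every holomorphic family $f$ and every $\eta>1$,
\[
\frac{\Per_f^*(n,0)}{d_n}=T_f+O\Bigl(\frac{\eta^n}{d^n}\Bigr).
\]
\end{mainth}

The convergence itself is due to Bassanelli--Berteloot
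\cite[Theorem 3.1]{BB11}. For rates after averaging over a circle of
multipliers, see Gauthier--Okuyama--Vigny \cite{GOV19}.

\subsection{Organization of this article}
Section \ref{sec:reduction} reduces Theorem \ref{th:main} to an $L^1$ estimate.
Section \ref{sec:dynamical} contains two lemmas in the dynamical plane, and
Section \ref{sec:rescaling} contains the rescaling argument. Theorem
\ref{th:main} is proved in Section \ref{sec:proof}, and Theorems
\ref{th:critical} and \ref{th:bif} in Section \ref{sec:consequences}.

\section{A reduction of Theorem \ref{th:main}}\label{sec:reduction}

\begin{notation}
We write $[z,w]\le1$ for the chordal distance on $\bP^1$, $g^\#$ for the chordal
derivative of a rational function $g$, and $\cF(g)$ for its Fatou set. In
$\bC^N$, $B(x,r)$ is a Euclidean ball, and $\|\rd F\|$ is the norm of the
differential of a holomorphic map $F$ into $\bP^1$. We normalize $\rd\rd^c$ by
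$\rd\rd^c\log|h|=[h=0]$. For distinct holomorphic maps $F,F'$ into $\bP^1$, we
then have
\[
\rd\rd^c\log[F,F']=[F=F']-F^*\omega-F'^*\omega.
\]
The letter $C$ denotes positive constants independent of $n$ and $k$.
\end{notation}

Locally on $\Lambda$, choose lifts $\tilde f_\lambda$ and $\tilde a$ to
$\bC^2\setminus\{0\}$ and put $\tilde F_j:=\tilde f_\lambda^j(\tilde a)$. The
Green function $G^\lambda=\lim_j d^{-j}\log\|\tilde f_\lambda^j\|$ differs from
$\log\|\cdot\|$ by a bounded function, and satisfies
$G^\lambda\circ\tilde f_\lambda=d\,G^\lambda$ (see \cite{Berteloot13}). Hence,
uniformly in $j$ and locally uniformly in $\lambda$,
\begin{equation}\label{eq:Green}
\log\|\tilde F_j\|=d^jG^\lambda(\tilde a)+O(1),\quad\text{and}\quad
T_a=\rd\rd^cG^\lambda(\tilde a).
\end{equation}

\begin{lemma}\label{lem:covering}
The projection $S\to\Lambda$ is a finite unramified covering.
\end{lemma}

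\begin{proof}
Consider the closed set $A_q:=\{f_\lambda^q(z)=z,\ (f_\lambda^q)'(z)=0\}$. Near
each of its points, $\{f_\lambda^q(z)=z\}$ is a graph over a ball in $\Lambda$,
on which the exact period is constant. This graph lies in $S$ if the multiplier
vanishes identically on it, and misses $S$ otherwise. So $S\cap A_q$ is closed
and locally a graph, hence a finite covering of $\Lambda$. Only finitely many
exact periods occur, since each $f_\lambda$ has at most $2d-2$ superattracting
cycles.
\end{proof}

Until the end of Section \ref{sec:proof}, $a$ and $Z$ are as in Theorem
\ref{th:main}, $\delta:=\delta(Z)$, and $p:=n-k$. Set
\[
u_{n,k}:=\log[F_n,F_k]-\sum_{z\in Z_p}\log[F_k,z],
\]
so that
\begin{equation}\label{eq:ddc}
\rd\rd^cu_{n,k}=\Per_a^Z(n,k)-F_n^*\omega-(1-\deg Z_p)F_k^*\omega
+\sum_{z\in Z_p}z^*\omega.
\end{equation}

\begin{lemma}\label{lem:u}
The function $u_{n,k}$ extends to a continuous and locally integrable function
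$\Lambda\to[-\infty,\infty)$. On each compact subset of $\Lambda$, there are
$C,\gamma_0>0$ such that for all $n>k\ge0$,
\begin{enumerate}
\item[(i)] $\log[F_n,F_k]\le u_{n,k}\le C$;
\item[(ii)] $u_{n,k}(\lambda)\ge-C$ if $F_k(\lambda)$ is within $\gamma_0$ of the
fiber of $Z$ over $\lambda$.
\end{enumerate}
Moreover, on $\Lambda$,
\begin{enumerate}
\item[(iii)] $\rd\rd^cu_{n,k}\ge-F_n^*\omega-F_k^*\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be a local section of $Z$ of exact period $q$. If $\gamma_0$ is small
and $[y,z(\lambda)]\le\gamma_0$, then
$[f_\lambda^q(y),z(\lambda)]\le[y,z(\lambda)]/2$. So $[f_\lambda^p(y),y]$ is
comparable to $[y,z(\lambda)]$ if $q|p$, and to $1$ otherwise, uniformly in $p$.
Thus $|u_{n,k}|\le C$ where $F_k$ is within $\gamma_0$ of $Z$. Elsewhere the
subtracted terms are bounded, and they are everywhere non-positive.

Locally, $u_{n,k}$ is the sum of a smooth function and $\log|h|$ for a
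meromorphic $h\not\equiv0$. By the upper bound just proved, $h$ is holomorphic.
This gives the extension, (i), (ii), and $\Per^Z_a(n,k)\ge0$. Then (iii) follows
from \eqref{eq:ddc}.
\end{proof}

By \eqref{eq:Green} and \eqref{eq:ddc}, the error in \eqref{eq:main} is locally
of the form $\rd\rd^c(u_{n,k}+O(1))$. Hence we have the following.

\begin{lemma}\label{lem:reduction}
The estimate \eqref{eq:main} holds if, for every compact $Q\subset\Lambda$,
\begin{equation}\label{eq:potential}
\|u_{n,k}\|_{L^1(Q)}\le C\eta^n\delta^k\quad\text{for all }n>k\ge0.
\end{equation}
\end{lemma}

\section{Two lemmas in the dynamical plane}\label{sec:dynamical}

Since non-constant holomorphic maps into $\bP^1$ are open, we have the
following.

\begin{fact}\label{fact:Fatou}
Let $g$ be a rational function and $\psi$ a non-constant holomorphic map from a
domain in $\bC^N$ to $\bP^1$. If $(g^\nu\circ\psi)_{\nu\ge0}$ is equicontinuous,
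then the image of $\psi$ lies in $\cF(g)$.
\end{fact}

\begin{lemma}\label{lem:trap}
Let $g$ be a rational function of degree $d$, and let $m\in\bN$. Let $X$ be a
compact set with $g(X)\subset X\subset\cF(g)\cup\Fix(g^m)$, and let
$x\in X\cap\cF(g)$. Then there is a compact $X'\subset X$ such that
$\{x\}\cup g(X')$ is contained in $X'$ and is at positive distance from
$X\setminus X'$, and
\begin{equation}\label{eq:noexpansion}
\limsup_{\nu\to\infty}\frac1\nu\log\sup_{X'}(g^\nu)^\#\le0.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the set of repelling points in $\Fix(g^m)$. The points of
$g^{-1}(Y)\setminus Y$ are non-periodic points of the Julia set, so they are not
in $X$. Since $Y$ is a finite union of repelling cycles, it has arbitrarily
small open neighborhoods $V$ with $X\cap g^{-1}(\overline V)\subset V$. Take one
with $x\notin\overline V$, and put $X':=X\setminus V$. The compact set
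$\{x\}\cup g(X')\subset X$ misses $\overline V$, which gives the first
assertion.

Let $\theta>0$. Each $y\in X'$ lies in $\cF(g)$ or on a non-repelling cycle. So
there is $\nu(y)\in\bN$ with $(g^{\nu(y)})^\#<e^{\theta\nu(y)}$ on a neighborhood
of $y$. Finitely many of these neighborhoods cover $X'$. Cutting any orbit in
$X'$ into the corresponding blocks gives
$\sup_{X'}(g^\nu)^\#\le C_\theta e^{\theta\nu}$ for all $\nu$.
\end{proof}

The next lemma says that a rapidly moving point feels only the generic local
degree of a cycle, even near a parameter where the local degree jumps.

\begin{lemma}\label{lem:super}
Let $h_\lambda(w)$ be holomorphic near $(\lambda_\infty,0)\in\bC^N\times\bC$, with
$h_\lambda(0)=0$ and $h_{\lambda_\infty}(w)=w^\sigma$, $\sigma\ge2$. Let $s\ge1$ be
the order of $h_\lambda$ at $0$ for generic $\lambda$, and let $w_*>0$ be small
enough. Suppose that $\lambda_n\to\lambda_\infty$, that $r_n\to0$ with
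$\log(1/r_n)=O(n)$, and that holomorphic functions $\Phi_n$ on a domain
$D\subset\bC^N$ converge locally uniformly to a non-constant $\Phi$ with
$|\Phi|<w_*$. Then, along a subsequence, there are points $\zeta_n$ in a compact
subset of $D$ such that
\[
\log\bigl|h^\nu_{\lambda_n+r_n\zeta_n}(\Phi_n(\zeta_n))\bigr|\ge-Cn(\nu+1)s^\nu
\quad\text{for all }\nu\ge0.
\]
\end{lemma}

\begin{proof}
For $|w|\le w_*$ and $\lambda$ near $\lambda_\infty$, we have
$|h_\lambda(w)|\le|w|/2$ and, by the Weierstrass preparation theorem,
\[
|h_\lambda(w)|\asymp\Bigl|\sum_{j=s}^\sigma b_j(\lambda)w^j\Bigr|,
\qquad b_\sigma=1,\quad b_s\not\equiv0.
\]
The case $s=\sigma$ is immediate, so let $s<\sigma$. We ignore the $j$ with
$b_j\equiv0$.

Let $o_j$ be the order of $b_j$ at $\lambda_\infty$. Let $\beta_j=\beta_j(n)$ be
the largest modulus of a Taylor coefficient of degree at most $o_j$ of
$\zeta\mapsto b_j(\lambda_n+r_n\zeta)$ at $0$. Then
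$r_n^{o_j}/C\le\beta_j\le C$, and the Taylor remainder is $O(r_n^{o_j+1})$. So
$|\log\beta_j|\le Cn$ and, along a subsequence,
$b_j(\lambda_n+r_n\zeta)/\beta_j$ tends to a non-zero polynomial. Fix a closed
ball $Q\subset D$ on which neither these polynomials nor $\Phi$ vanish.

The function $\Theta(x):=\max_j(\log\beta_j+jx)$ is convex and piecewise linear,
with integer slopes from $s$ to $\sigma$. It has at most $\sigma$ corners, all in
$[-Cn,Cn]$. There is $C_0$, independent of $n$, such that for $\zeta\in Q$ and
$|w|\le w_*$,
\[
\log|h_{\lambda_n+r_n\zeta}(w)|\le\Theta(\log|w|)+C_0,
\]
and such that the left hand side is at least $\Theta(\log|w|)-C_0$ whenever
$\log|w|$ is at distance at least $C_0$ from all the corners. Indeed, in the
latter case one term of the sum dominates the others. Let $x_*+C_0$ be the
leftmost corner.

Put $w_\nu(\zeta):=h^\nu_{\lambda_n+r_n\zeta}(\Phi_n(\zeta))$. Let
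$[\alpha_\nu,\alpha'_\nu]$ be the range of $\log|w_\nu|$ on the connected set $Q$,
and let $\ell_\nu\in[0,\infty]$ be its length. Every interval of length
$C_1:=2C_0(\sigma+1)$ contains a point at distance at least $C_0$ from the
corners. Hence, if $\ell_\nu\ge C_1$,
\[
\alpha'_{\nu+1}\ge\Theta(\alpha'_\nu)-\sigma C_1-C_0,\qquad
\alpha_{\nu+1}\le\Theta(\alpha_\nu)+C_0.
\]
The slopes of $\Theta$ to the right of $x_*+C_0$ are at least $2$. So, if also
$\alpha_\nu\ge x_*$, then $\ell_{\nu+1}\ge2\ell_\nu-C_2$, where
$C_2:=\sigma C_1+3C_0$.

For fixed $\nu$, $w_\nu\to\Phi^{\sigma^\nu}$ as $n\to\infty$. Since $|w_\nu|$
decreases in $\nu$, we may replace $\Phi_n$ by one of the $w_\nu$, keeping $Q$,
and assume that $\ell_0\ge C_2$ for large $n$. Let $\nu_*$ be the least $\nu$ with
$\alpha_\nu\le x_*$. By induction $\ell_\nu\ge C_2$ for $\nu\le\nu_*$. If
$\nu_*\ge1$, this gives
\[
\alpha'_{\nu_*}\ge\Theta(x_*)-C_2\ge-Cn,
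\]
and if $\nu_*=0$ the bound $\alpha'_{\nu_*}\ge-Cn$ is clear. So there is
$\zeta_n\in Q$ with $-Cn\le\log|w_{\nu_*}(\zeta_n)|\le x_*$. At $\zeta_n$, we have
$\log|w_\nu|\ge-Cn$ for $\nu\le\nu_*$. For $\nu\ge\nu_*$ we have
$\log|w_\nu|\le x_*$, and therefore $\log|w_{\nu+1}|\ge s\log|w_\nu|-Cn$. The
lemma follows.
\end{proof}

\section{On the propagation of small values of $u_{n,k}$}\label{sec:rescaling}

By a \emph{chart}, we mean an identification of an open subset of $\Lambda$ with
a neighborhood of $\overline B(0,2)\subset\bC^N$. In a chart, there is $L>1$ such
that on $\overline B(0,2)$,
\begin{equation}\label{eq:Lip}
\begin{gathered}
[f_\lambda(z),f_{\lambda'}(z')]\le L([z,z']+|\lambda-\lambda'|),\\
\|\rd F_j\|\le L^n\quad(n\in\bN,\ 0\le j\le n).
\end{gathered}
\end{equation}
In this section, $n$ runs through an infinite subset of $\bN$, $k=k(n)<n$, and
$u:=u_{n,k}$. We often suppress the dependence on $n$, and all estimates are for
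large $n$.

\begin{proposition}\label{prop:key}
Let $\epsilon>0$ and $K:=e^{\epsilon n}$. Suppose that $u\le-K^5\delta^k$ on
$B(x_n,L^{-n})$ for some points $x_n\in B(0,1/4)$. Then, for all large $n$,
\[
u\le-K^3\delta^k\quad\text{and}\quad\|\rd F_n\|\le K\quad\text{on }B(0,1/4).
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{Enlarging the ball}
Let $R$ be the largest number in $(0,1]$ such that
\[
\|\rd F_j\|\le K/R\quad\text{on }\overline B(x_n,R)\text{ for all }j\le n.
\]
By \eqref{eq:Lip}, $R\ge\min\{1,KL^{-n}\}$. Put $\Omega:=B(x_n,(1-1/K)R)$.

By Lemma \ref{lem:u}, $u+CK^2|\lambda-x_n|^2/R^2$ is plurisubharmonic on
$B(x_n,R)$ and bounded above there by a constant times $K^2$. Its supremum on
$B(x_n,\rho)$ is a convex function of $\log\rho$. Comparing the radii $L^{-n}$,
$(1-1/K)R$ and $R$, we obtain
\begin{equation}\label{eq:deep}
u\le CK^2-\frac{K^5\delta^k}{Kn\log L}\le-K^3\delta^k\quad\text{on }\Omega.
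\end{equation}
When $R=1$, this gives the conclusion of the proposition. So we assume that
$R<1$ along a subsequence, and seek a contradiction. By the maximality of $R$,
there is $\lambda_n\in\overline B(x_n,R)$ with
\begin{equation}\label{eq:touch}
\max_{j\le n}\|\rd F_j(\lambda_n)\|=K/R.
\end{equation}

By \eqref{eq:deep}, Lemma \ref{lem:u}(i) and \eqref{eq:Lip},
\begin{equation}\label{eq:relation}
[F_{j+p},F_j]\le\exp(-K^2\delta^k)\quad\text{on }\Omega,\text{ for }k\le j\le3n.
\end{equation}
In particular, each $F_j$ with $j\le3n$ is uniformly $o(1)$-close on $\Omega$ to
some $F_{j'}$ with $j'\le n$.

\begin{claim}\label{cl:normal}
There is $\Gamma>0$, independent of $n$, such that
$\|\rd F_j\|\dist(\cdot,\partial\Omega)\le\Gamma$ on $\Omega$ for all $j\le n$.
\end{claim}

\begin{proof}
Let $\Gamma_n$ be the maximum of the left hand side, attained at $y\in\Omega$ and
$j\le n$. Suppose that $\Gamma_n\to\infty$ along a subsequence, and put
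$\rho:=1/\|\rd F_j(y)\|\to0$. For every $j'\le n$, the map
$\zeta\mapsto F_{j'}(y+\rho\zeta)$ is $2$-Lipschitz on $B(0,\Gamma_n/2)$. So we may
assume that $y\to y_\infty$ and that $F_j(y+\rho\,\cdot)$ tends to a non-constant
$\chi:\bC^N\to\bP^1$.

For each $\nu$, the map $f_{y_\infty}^\nu\circ\chi$ is the limit of
$F_{j+\nu}(y+\rho\,\cdot)$. It is $2$-Lipschitz by the remark following
\eqref{eq:relation}. By Fact \ref{fact:Fatou}, $\chi$ omits the Julia set of
$f_{y_\infty}$. This contradicts Picard's theorem.
\end{proof}

Whether or not $\lambda_n\in\Omega$, Claim \ref{cl:normal} and \eqref{eq:touch}
give $\dist(\lambda_n,\partial\Omega)\le CR/K$.

\subsection{The choice of a scale}
Put $\gamma:=1/(4L)$. For $RK^{-1/2}\le\rho\le RK^{-1/4}$, let $t(\rho)$ be the
least $j$ with $\diam F_j(\overline B(\lambda_n,\rho))\ge\gamma$. By
\eqref{eq:touch} and Cauchy's estimate, $t(\rho)\le n$. By \eqref{eq:Lip},
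$t(\rho)\to\infty$ uniformly as $n\to\infty$, and
\begin{equation}\label{eq:diam}
\diam F_j(\overline B(\lambda_n,\rho))\le L(\gamma+2\rho)\le1/2
\quad\text{for }j\le t(\rho).
\end{equation}

Let $\rho_\kappa:=2^{-\kappa}RK^{-1/4}$ for the integers
$0\le\kappa\le\kappa_*:=\lfloor\log_2K^{1/4}\rfloor$. Fix a constant $A$ with
$A\kappa_*\ge2n$ for large $n$, and choose $\kappa$ minimizing
$t(\rho_\kappa)-A\kappa$. The minimum is at most $-n$, so
$\kappa\ge n/A\to\infty$. Set
\[
r:=\rho_\kappa,\qquad i:=t(r),\qquad\Psi_j(\zeta):=F_j(\lambda_n+r\zeta).
\]
Then $r\le K^{-1/4}$, $\log(1/r)=O(n)$ and, by minimality,
\[
0\le i-t(2^\tau r)\le A\tau\quad\text{for }\tau=0,1,\dots,\kappa.
\]

Passing to a subsequence, we may assume the following.
\begin{itemize}
\item $\lambda_n\to\lambda_\infty$. We put $g:=f_{\lambda_\infty}$.
\item For each $\tau\ge0$, $i-t(2^\tau r)$ is eventually equal to an integer
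$l_\tau\le A\tau$. The sequence $(l_\tau)$ is non-decreasing, and $l_0=0$.
\item For each $l\ge0$, $\Psi_{i-l}$ tends locally uniformly on $\bC^N$ to a map
$\phi_l$. Indeed, on $B(0,2^\tau)$ the sequence is normal by \eqref{eq:diam} if
$l\ge l_\tau$. If $l<l_\tau$, it is obtained from $\Psi_{i-l_\tau}$ by $l_\tau-l$
iterations.
\item The balls $(\Omega-\lambda_n)/r$ tend to an open real half-space
$\bH\subset\bC^N$ with $0\in\partial\bH$. Indeed, their radii tend to infinity,
and their boundaries pass within $CK^{-1/2}$ of $0$.
\end{itemize}
We have $g\circ\phi_{l+1}=\phi_l$ and
\begin{equation}\label{eq:size}
\gamma\le\diam\phi_{l_\tau}(\overline B(0,2^\tau))\le1/2.
\end{equation}
So $\phi_0$ is non-constant, and hence so is every $\phi_l$. By Liouville's
theorem, $l_\tau\to\infty$.

By Claim \ref{cl:normal} and the remark following \eqref{eq:relation}, every
sequence $(\Psi_{j_n})$ with $j_n\le3n$ has a subsequence converging locally
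uniformly on $\bH$, and the limit $\psi$ satisfies
\begin{equation}\label{eq:bound}
\|\rd\psi\|\dist(\cdot,\partial\bH)\le\Gamma\quad\text{on }\bH.
\end{equation}
For $l\ge0$, let $\cL_l$ be the set of all such limits with $i-l\le j_n\le2n$. If
$\psi\in\cL_l$, then every $g^\nu\circ\psi$ satisfies \eqref{eq:bound}.

\subsection{A relation shared by all the limits}

\begin{claim}\label{cl:relation}
For every $l\ge0$, there are $m\in\bN$ and a non-empty open set $W\subset\bH$ with
the following property. For every $\zeta\in W$, there is $\zeta'\in\bH$ such that
\begin{equation}\label{eq:shared}
\psi(\zeta)=g^m(\psi(\zeta'))
\end{equation}
for all $\psi\in\cL_l$. Moreover, $\{\psi(\zeta):\psi\in\cL_l\}$ is contained in a
compact set $X'$ satisfying \eqref{eq:noexpansion}.
\end{claim}

\begin{proof}
We first obtain \eqref{eq:shared} for $\psi=\phi_l$. Put
$\chi_\tau:=\phi_{l_\tau}(2^\tau\,\cdot)$. Since $l_\tau\le A\tau$, we have
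$l_{\tau+1}-l_\tau\le2A$ for infinitely many $\tau$. For these $\tau$, the maps
\[
\chi_\tau=g^{l_{\tau+1}-l_\tau}\circ\chi_{\tau+1}(\cdot/2)
\]
form a normal family on $B(0,2)$ with non-constant limits, by \eqref{eq:size}. By
Hurwitz's theorem, infinitely many of them take one common value on
$\bH\cap B(0,1)$. As $\bH$ is invariant under positive dilations, there are
$\tau<\tau'$ with $l\le l_\tau<l_{\tau'}$ and
$\phi_{l_\tau}(\bH)\cap\phi_{l_{\tau'}}(\bH)\neq\emptyset$. Put
$m:=l_{\tau'}-l_\tau$. Applying $g^{l_{\tau'}-l}$, we see that the open set
\[
W:=\bH\cap\phi_l^{-1}\bigl(g^m(\phi_l(\bH))\bigr)
\]
is not empty. Fix $\zeta\in W$, and $\zeta'\in\bH$ with
$\phi_l(\zeta)=g^m(\phi_l(\zeta'))$.

Let $\cM$ be the set of holomorphic $\psi:\bH\to\bP^1$ which satisfy
\eqref{eq:shared} and for which every $g^\nu\circ\psi$, $\nu\ge0$, satisfies
\eqref{eq:bound}. It is compact, invariant under $\psi\mapsto g\circ\psi$, and
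contains $\phi_l$. Put $X:=\{\psi(\zeta):\psi\in\cM\}$. A non-constant
$\psi\in\cM$ takes values in $\cF(g)$ by Fact \ref{fact:Fatou}, and a constant one
is a fixed point of $g^m$. So Lemma \ref{lem:trap} applies to $X$ and
$x:=\phi_l(\zeta)$, and gives a set $X'$.

Put $i_0:=i-l$. By Hurwitz's theorem, there are $\zeta'_n\to\zeta'$ with
$\Psi_{i_0+m}(\zeta'_n)=\Psi_{i_0}(\zeta)$. The sequences
\[
y_j:=\Psi_j(\zeta),\qquad y'_j:=\Psi_{j+m}(\zeta'_n)\qquad(j\ge i_0)
\]
are the orbits of one point under two maps whose parameters differ by $O(r)$.
Let $J\le2n$ be maximal such that $[y_j,y'_j]\le r^{1/2}$ for $i_0\le j\le J$.

Every limit of $\Psi_{j_n}$ with $i_0\le j_n\le J$ belongs to $\cM$. So there are
points $\xi_j\in X$, $i_0\le j\le J$, with $\xi_{i_0}=x$ and
$\max_j[\xi_j,y_j]\to0$. Then $\max_j[\xi_{j+1},g(\xi_j)]\to0$. By the separation
in Lemma \ref{lem:trap} and induction on $j$, all the $\xi_j$ lie in $X'$ for
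large $n$.

It remains to show that $J=2n$. By \eqref{eq:noexpansion}, fix $\nu$ with
$\sup_{X'}(g^\nu)^\#<e^{\epsilon\nu/20}$. This bound persists near $X'$ for
parameters near $\lambda_\infty$. Hence
\[
[y_{j+\nu},y'_{j+\nu}]\le e^{\epsilon\nu/20}[y_j,y'_j]+Cr\qquad(i_0\le j\le J).
\]
Start from $y_{i_0}=y'_{i_0}$, and use \eqref{eq:Lip} for the last incomplete block
of steps. We get
\[
[y_j,y'_j]\le CnK^{1/10}r\qquad(i_0\le j\le J+1).
\]
Since $r^{1/2}\le K^{-1/8}$, the right hand side is less than $r^{1/2}$ for large
$n$. Hence $J=2n$.
\end{proof}

\subsection{Superattracting limits}

\begin{claim}\label{cl:super}
No element of $\cL_0$ is a constant equal to a superattracting periodic point of
$g$.
\end{claim}

\begin{proof}
Suppose that, along a subsequence, $\Psi_{j_n}$ tends to such a point $z_\infty$,
of exact period $q$. Take $\zeta\in W$ as in Claim \ref{cl:relation} for $l=0$. Let
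$V$ be an open neighborhood of the cycle whose closure lies in its basin. Let
$j'\le j_n$ be the least index $\ge i$ with $\Psi_{j'}(\zeta)\in V$.

If $j'=i$ infinitely often, put $\psi:=\phi_0$. Otherwise let $\psi\in\cL_0$ be a
limit of $\Psi_{j'-1}$. In the latter case $\psi(\zeta)$ lies in the basin but not
in $V$, so it is not periodic, and $\psi$ is non-constant by \eqref{eq:shared}. In
both cases, $\psi$ is non-constant and $\psi(\zeta)$ lies in the basin.

Let $z(\lambda)$ be the continuation of $z_\infty$. Take a B\"ottcher coordinate
of $g^q$ at $z_\infty$, and translate it to a coordinate $w$ vanishing at
$z(\lambda)$. In this coordinate $f_\lambda^q$ becomes a germ $h_\lambda$ as in
Lemma \ref{lem:super}, of generic order $s$. Fix a small $w_*$. By composing
$\psi$ with an iterate of $g$, we find a ball $D\Subset\bH$ and times
$j_0\le2n+O(1)$ such that, along a subsequence, $\Psi_{j_0}$ tends to a
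non-constant map of $D$ into $\{|w|<w_*\}$. Let $\zeta_n\in D$ be given by Lemma
\ref{lem:super}, applied to the $w$-coordinate of $\Psi_{j_0}$.

Let $\nu\ge0$ be least such that $j:=j_0+q\nu\ge k$. Then $q\nu\le k+q$ and
$j\le3n$. If $q|p$, then $[\Psi_{j+p},\Psi_j]$ is comparable at $\zeta_n$ to the
modulus of the $w$-coordinate of $\Psi_j$, because $|h_\lambda(w)|\le|w|/2$. If
$q\nmid p$, it is comparable to $1$. So Lemma \ref{lem:super} and
\eqref{eq:relation} give
\begin{equation}\label{eq:compare}
K^2\delta^k\le Cn^2s^\nu.
\end{equation}

If $(\lambda_\infty,z_\infty)\notin Z$, then either $s=1$ or
$(\lambda_\infty,z_\infty)\in S\setminus Z$. In both cases $s\le\delta^q$, so
$s^\nu\le\delta^{k+q}$, and \eqref{eq:compare} fails for large $n$. It also fails
if $\nu=0$. In the remaining case, $(\lambda_\infty,z_\infty)\in Z$ and $j_0<k$.
Then $\Psi_k(\zeta_n)$ is within $\gamma_0$ of $Z$, since $w_*$ is small. By Lemma
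\ref{lem:u}(ii), this contradicts \eqref{eq:deep}.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:key}}
We now pull \eqref{eq:relation} back to times before $i$.

\begin{claim}\label{cl:pullback}
For every $l\ge0$, $\Psi_{i-l+p}\to\phi_l$ locally uniformly on $\bH$.
\end{claim}

\begin{proof}
Along the $n$ with $k\le i-l$, this follows from \eqref{eq:relation}. So let
$k>i-l$. Put
\[
\Delta_\lambda(z,z'):=[f_\lambda(z),f_\lambda(z')]/[z,z'],\qquad
\Delta_\lambda(z,z):=f_\lambda^\#(z).
\]

First, $\Delta_{\lambda_\infty}(\psi,\psi')$ cannot vanish on a non-empty open set
if $\psi,\psi'\in\cL_l$. If it did, then $g\circ\psi=g\circ\psi'$ on $\bH$. By
\eqref{eq:shared}, $\psi=\psi'$ on $W$, and hence on $\bH$. Then $g^\#\circ\psi$
vanishes on an open set, so $\psi$ is a constant equal to a critical point of $g$.
This point is periodic by \eqref{eq:shared}. Since $\phi_1,\dots,\phi_l$ are
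non-constant, $\psi\in\cL_0$, which contradicts Claim \ref{cl:super}.

Fix a ball $D\Subset\bH$ so small that every map satisfying \eqref{eq:bound} sends
a fixed neighborhood of $\overline D$ to a set of diameter less than $1/2$. Then,
for large $n$,
\begin{equation}\label{eq:step}
\int_D\log\Delta_{\lambda_n+r\zeta}\bigl(\Psi_j(\zeta),\Psi_{j+p}(\zeta)\bigr)\ge-C
\qquad(i-l\le j<k),
\end{equation}
the integral being for Lebesgue measure. To see this, it suffices to consider
sequences $j=j_n$ for which $(\Psi_j,\Psi_{j+p})$ converges to a pair
$(\psi,\psi')$ in $\cL_l$. Near $\overline D$, these maps have convergent lifts to
$\bC^2\setminus\{0\}$. The quotient
$\det(\tilde f_\lambda(P),\tilde f_\lambda(P'))/\det(P,P')$ is a polynomial in
$(P,P')$ with holomorphic coefficients. So the integrand is $\log|h_n|+O(1)$, where
the $h_n$ are holomorphic and converge near $\overline D$. Their limit is not
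identically zero by the previous paragraph, so the integrals are bounded below.

Summing \eqref{eq:step} over $j$ and using \eqref{eq:relation}, we get
\[
\int_D\log[\Psi_{i-l+p},\Psi_{i-l}]\le\int_D\log[\Psi_{k+p},\Psi_k]+Cn
\longrightarrow-\infty.
\]
If a subsequence of $\Psi_{i-l+p}$ had a limit other than $\phi_l$, the left hand
side would stay bounded along it, by the same argument with lifts.
\end{proof}

We have $p\to\infty$. Otherwise Claim \ref{cl:pullback} would give
$g^p\circ\phi_0=\phi_0$ for some $p\in\bN$, and so $g^p=\mathrm{Id}$. Thus
$i\le i-l+p\le2n$ for each $l$ and all large $n$, and Claim \ref{cl:pullback} shows
that
\[
\phi_l\in\cL_0\quad\text{for every }l\ge0.
\]
Take $W$ from Claim \ref{cl:relation} for $l=0$, a point $\zeta\in W$ with
$\rd\phi_0(\zeta)\neq0$, and the corresponding set $X'$. Then $\phi_l(\zeta)\in X'$
for every $l$. By \eqref{eq:size} and Cauchy's estimate,
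$\|\rd\phi_{l_\tau}(\zeta)\|=O(2^{-\tau})$. Since $l_\tau\le A\tau$,
\eqref{eq:noexpansion} gives
\[
\|\rd\phi_0(\zeta)\|
=(g^{l_\tau})^\#(\phi_{l_\tau}(\zeta))\,\|\rd\phi_{l_\tau}(\zeta)\|
\le e^{o(\tau)}2^{-\tau}\longrightarrow0\quad\text{as }\tau\to\infty.
\]
This contradiction proves Proposition \ref{prop:key}.\qed

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{The case $T_a\neq0$}\label{sec:active}
We prove \eqref{eq:potential}. Fix a chart. We first show that for all large $n$,
all $k<n$ and all $x\in B(0,1/4)$,
\begin{equation}\label{eq:sup}
\sup_{B(x,L^{-n})}u_{n,k}>-\eta^n\delta^k.
\end{equation}
Suppose not, and take $\epsilon>0$ with $e^{5\epsilon}\le\eta$ and
$e^{2\epsilon}<d$. The hypothesis of Proposition \ref{prop:key} then holds along
some sequence $(n,k(n))$.

Since $\Lambda$ is connected, there is a finite chain of charts, starting with the
given one, such that consecutive balls $B(0,1/4)$ intersect and the last one meets
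$\supp T_a$. The conclusion of Proposition \ref{prop:key} in one chart implies its
hypothesis in the next, with $3\epsilon/5$ in place of $\epsilon$ and with $x_n$ a
fixed point of the intersection. Hence $\|\rd F_n\|\le e^{\epsilon n}$ on the last
ball, and $F_n^*\omega/d^n\to0$ there along our sequence. This is impossible,
because that ball meets $\supp T_a$. So \eqref{eq:sup} holds.

By Lemma \ref{lem:u} and \eqref{eq:Lip}, $u_{n,k}+CL^{2n}|\lambda-x|^2$ is
plurisubharmonic and uniformly bounded above on $B(x,3L^{-n})$. Take
$y\in B(x,L^{-n})$ with $u_{n,k}(y)>-\eta^n\delta^k$, and apply the sub-mean value
inequality on $B(y,2L^{-n})\supset B(x,L^{-n})$. It shows that the mean of
$|u_{n,k}|$ on $B(x,L^{-n})$ is at most $C\eta^n\delta^k$. Integrating in $x$, we get
\[
\|u_{n,k}\|_{L^1(B(0,1/8))}\le C\eta^n\delta^k
\]
for large $n$. The finitely many remaining pairs $(n,k)$ only affect $C$. As the
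chart is arbitrary, \eqref{eq:potential} holds, and Lemma \ref{lem:reduction} gives
\eqref{eq:main}.

\subsection{The case $T_a=0$}
We use the following local theorem, in which $\bD$ is the unit disk.

\begin{theorem}[{Dujardin--Favre \cite[Theorem 1.1]{DF08}}]\label{th:local}
Let $h_t:\bD\to\bC$ be a holomorphic family over a connected complex manifold, with
$h_t(0)=0$. Let $b(t)$ be holomorphic, with $b(t_0)=0$ for some $t_0$. Suppose that
all the $h_t^j(b(t))$, $j\ge0$, are defined and lie in $\bD$. Then one of the
following holds.
\begin{enumerate}
\item The point $0$ is attracting or superattracting for every $t$.
\item There is $j\in\bN$ with $h_t^j(b(t))=b(t)$ for every $t$.
\item The multiplier $h_t'(0)$ is a constant of modulus $1$ and not a root of
unity, every $h_t$ is linearizable at $0$, and $b(t)$ lies in the interior of the
linearization domain.
\end{enumerate}
\end{theorem}

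If $a(\lambda)$ is preperiodic for no $\lambda$, then $\Per_a^Z(n,k)=0$ and
\eqref{eq:main} is trivial. So suppose that $z_*:=F_{j_0}(\lambda_*)$ is periodic
under $f_{\lambda_*}$, of exact period $q$, for some $\lambda_*$ and $j_0$.

Since $T_a=0$, locally $G^\lambda(\tilde a)=\operatorname{Re}h$ with $h$
holomorphic. By \eqref{eq:Green}, the norms of $e^{-d^jh}\tilde F_j$ are bounded
above and away from $0$. So the $\|\rd F_j\|$ are locally uniformly bounded. By
Lemma \ref{lem:u}, the $u_{n,k}$ are then locally uniformly bounded above, and
locally become plurisubharmonic after adding one smooth function. Fix a parameter
$\lambda'$ at which $a$ is not preperiodic. The compactness theorem for subharmonic
functions \cite[Theorem 4.1.9]{Hormander}, applied to
$u_{n,k}/(1+|u_{n,k}(\lambda')|)$ on the connected manifold $\Lambda$, gives
\[
\|u_{n,k}\|_{L^1(Q)}\le C(1+|u_{n,k}(\lambda')|).
\]
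It therefore suffices to find one such $\lambda'$ with
\begin{equation}\label{eq:onepoint}
u_{n,k}(\lambda')\ge-C\eta^n\delta^k\quad\text{for all }n>k\ge0.
\end{equation}

Suppose first that $z_*$ is attracting or superattracting. Let $s$ be the generic
local degree of $f_\lambda^q$ at its continuation. Choose $\lambda'$ near
$\lambda_*$, outside countably many proper analytic subsets, so that this local
degree is $s$ and the orbit $(F_j(\lambda'))$ is infinite and converges to the cycle.
The distance from $F_k(\lambda')$ to the cycle is at least $\exp(-C(k+1)s^{k/q})$.
For large $k$, $[F_n,F_k](\lambda')$ is at least a constant times this distance. For
each of the remaining $k$, it is bounded away from $0$ uniformly in $n>k$. This
gives \eqref{eq:onepoint} if the cycle is not in $Z$. If it is in $Z$, we use Lemma
\ref{lem:u}(ii) for large $k$ instead.

Suppose next that $z_*$ is repelling or indifferent. Take a holomorphic disk through
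$\lambda_*$ on which $a$ is not persistently preperiodic. After shrinking the disk
and taking a ramified covering, $z_*$ continues holomorphically as a fixed point of
$f_\lambda^q$. By equicontinuity, we may also assume that all the $F_{j_0+qj}$ map the
disk into a small neighborhood of $z_*$. Theorem \ref{th:local} applies, and only
case (3) is possible.

Choose $\lambda'$ in the disk, near $\lambda_*$, at which $a$ is not preperiodic.
Then $F_{j_0}(\lambda')$ lies in a Siegel disk of $f_{\lambda'}$ of period $q$, and
is not its center. Let $\xi$ be the multiplier. For $k\ge j_0$, and hence for all $k$
by the Lipschitz continuity of $f_{\lambda'}$,
\[
[F_n,F_k](\lambda')\ge
\begin{cases}
|\xi^{p/q}-1|/C&\text{if }q|p,\\
1/C&\text{otherwise.}
\end{cases}
\]
Now apply Subsection \ref{sec:active} to the constant family $f_{\lambda'}$ over
$\bP^1$ and the marked point $\mathrm{Id}$, whose activity current has mass $1$. With
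$Z=\emptyset$ and $k=0$, \eqref{eq:potential} reads
\[
\bigl\|\log[f_{\lambda'}^p,\mathrm{Id}]\bigr\|_{L^1(\bP^1)}\le C\eta^p.
\]
If $q|p$, then $[f_{\lambda'}^p,\mathrm{Id}]\le C|\xi^{p/q}-1|$ on a fixed
neighborhood of the center of the Siegel disk. Hence
$\log|\xi^{p/q}-1|\ge-C\eta^p$. This gives \eqref{eq:onepoint}, and completes the
proof of Theorem \ref{th:main}.\qed

\section{Proofs of Theorems \ref{th:critical} and \ref{th:bif}}
\label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{th:critical}]
If $c$ is persistently preperiodic, there are only finitely many distinct maps $F_n$.
Then $T_c=0$ and the divisors in question have locally uniformly bounded mass, so
there is nothing to prove. Assume that $c$ is not persistently preperiodic.

The graph of $c$ misses $E$. Indeed, a local section $z$ of $E$ is a critical point
of constant multiplicity $d-1$. So if $c(\lambda_0)=z(\lambda_0)$, then for $\lambda$
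near $\lambda_0$, $z(\lambda)$ is the only critical point of $f_\lambda$ near
$z(\lambda_0)$. This would force $c\equiv z$ near $\lambda_0$.

In particular $e\le1$, since for $e=2$ all the critical points lie in $E$. Hence
$\deg E_p=e$ for all $p$. As $E$ is totally invariant, the graph of every $F_k$ misses
$E$, and $\Per_c^E(n,k)=\Per_c(n,k)$. The numbers $d^n+(1-e)d^k$ and
$d^n+d^{(1-e)k}$ differ by at most $1$. So Theorem \ref{th:main} with $Z=E$ gives
\eqref{eq:DF}.

By \cite[\S4.2]{Okuyama14}, $\Per_c(n,0)=\sum_{m|n}\Per_c^*(m)$. M\"obius inversion
and \eqref{eq:DF} for $k=0$ give
\[
\Per_c^*(n)-d_nT_c=\sum_{m|n}\mu(n/m)\bigl(\Per_c(m,0)-(d^m+1)T_c\bigr)
=O\Bigl(\sum_{m\le n}\eta^m\Bigr)=O(\eta^n),
\]
which is \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bif}]
Suppose first that all the critical points $c_1,\dots,c_{2d-2}$ are marked. Then
$T_f=\sum_jT_{c_j}$ by DeMarco's formula \cite[Theorem 1.4]{DeMarco03}. By
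\cite[Lemma 6.1]{Okuyama14}, every parameter has a neighborhood on which
$\Per_f^*(n,0)=\sum_j\Per_{c_j}^*(n)$ for all large $n$. The theorem follows by summing
\eqref{eq:exact} over $j$.

In general, desingularize an irreducible component, dominating $\Lambda$, of the space
of parameters together with an ordering of the critical points. This gives a proper,
surjective and generically finite holomorphic map $\pi:\Lambda'\to\Lambda$ from a
connected manifold over which the critical points are marked. Both $T_f$ and
$\Per_f^*(n,0)$ have local potentials which pull back to the corresponding ones on
$\Lambda'$. It remains to apply the estimate on $\Lambda'$ to $\pi^*\varphi$ and to
divide by $\deg\pi$.
\end{proof}

\end{document}
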